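# Homogenization inside the plasmonic spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study periodic composites whose inclusions have a real negative conductivity $a$. Homogenization was known only under uniform energy estimates, which fail where the plasmonic resonances accumulate. We determine the limit across the whole negative axis. Either the solutions converge in measure with respect to $a$, or they fluctuate according to an explicit Cauchy law. They converge in every domain exactly where the homogenized matrix is definite, with the classical rate $\varepsilon$ in smooth domains. At the other contrasts the shape of the sample decides. Ellipsoids homogenize every composite, no convex polytope does, and among smooth planar convex domains of positive curvature only ellipses do. We also identify the full limit spectrum of the Neumann–Poincaré operator, including its boundary layer part.

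## 1. Introduction

### 1.1. The problem

We use the setting of Bonnetier, Dapogny and Triki [5]. Let $d\ge2$ and $Y=(0,1)^d$. A *domain* is a bounded connected Lipschitz open set $\Omega\subset\mathbb R^d$. An *inclusion* is a connected open set $\omega\Subset Y$ of class $C^2$ with $Y\setminus\overline\omega$ connected. Let $\omega_\varepsilon$ be the union of the sets $\varepsilon(k+\omega)$, $k\in\mathbb Z^d$, for which $\varepsilon(k+\overline Y)\subset\Omega$. For a *contrast* $a\in\mathbb C$, consider

$$
L_\varepsilon(a)u_\varepsilon:=-\operatorname{div}(A_\varepsilon\nabla u_\varepsilon)=f,\qquad u_\varepsilon\in H^1_0(\Omega),\qquad A_\varepsilon=1+(a-1)1_{\omega_\varepsilon}. \tag{1}
$$

Negative contrasts describe a lossless metal in a dielectric.

For open sets $D\subset O$, let $P_O$ be the orthogonal projection of $L^2(\mathbb R^d)^d$ onto the closure of $\nabla C_c^\infty(O)$. Put

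$$
T(O,D)=P_O1_DP_O,\qquad T_\varepsilon=T(\Omega,\omega_\varepsilon),\qquad \lambda=\frac1{1-a}.
$$

On gradients, $L_\varepsilon(a)$ is represented by $1-T_\varepsilon/\lambda$. Apart from $0$ and $1$, the spectrum of $T_\varepsilon$ is an affine image of the Neumann–Poincaré spectrum of $\omega_\varepsilon$. So (1) is well posed outside a countable set of *resonances*. These accumulate on the *limit spectrum*

$$
\sigma_\infty=\{\lambda:\ \lambda_n\to\lambda\text{ for some }\varepsilon_n\to0,\ \lambda_n\in\sigma(T_{\varepsilon_n})\},
$$

which can contain intervals. The inverses $L_\varepsilon(a)^{-1}$ are uniformly bounded for small $\varepsilon$ exactly when $\lambda\notin\sigma_\infty$.

Let $A=1+(a-1)1_{\omega+\mathbb Z^d}$. The cell problem

$$
\operatorname{div}(AE_\xi)=0,\qquad E_\xi=\xi+\nabla(\chi\cdot\xi),\qquad \chi\text{ periodic with mean zero},
$$

is well posed outside a compact countable set $\Sigma\subset(-\infty,0]$, which contains $-1$. The homogenized matrix is defined by $A^*(a)\xi=\int_YAE_\xi$. It is symmetric, holomorphic on $\mathbb C\setminus\Sigma$, and real for real $a$. We write $L_0(a)=-\operatorname{div}A^*(a)\nabla$ on $H^1_0(\Omega)$, and $u_0(a)=L_0(a)^{-1}f$ when the inverse exists.

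Call a negative contrast $a\notin\Sigma$ *definite* if $A^*(a)$ is positive or negative definite. Call it *hyperbolic* if $A^*(a)$ has eigenvalues of both signs. All but countably many negative contrasts are of one of these two types, and both types occur (Section 2).

The paper [5] raises two questions. When does (1) homogenize for $a<0$? What is $\sigma_\infty$?

### 1.2. Previous results

Bunoiu and Ramdani [8] proved homogenization for small $|a|$. In [5] it is proved for small or large $|a|$, and otherwise under the assumption that $u_\varepsilon$ is bounded in $H^1$. Bunoiu, Chesnel, Ramdani and Rihani [7] treated Neumann conditions and Maxwell's equations, again at small or large contrast. The framework of [10] needs a $T$-coercivity type hypothesis, or dimension one. For laminates, Waurick [18] takes the limit at complex parameters and then continues it analytically. I know of no homogenization theorem for (1) at real contrasts inside $\sigma_\infty$ that does not assume a bound on the solutions.

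On the second question, [5] follows Allaire and Conca [2] in splitting $\sigma_\infty$ into a Bloch spectrum and a boundary layer spectrum. The latter is defined by a weak lower bound on the energy of eigenfunctions near $\partial\Omega$. It is not identified with the spectrum of any operator, and localization of those eigenfunctions is not obtained.

At a hyperbolic contrast, the homogenized problem is a Dirichlet problem for a wave-type equation, as in John [12] and in the theory of internal waves. In that theory, ellipsoids have polynomial modes [3], while attractors produce continuous spectrum under dynamical hypotheses [9, 11].

### 1.3. Results

Throughout, $\|\cdot\|$ is the $L^2$ norm, $H_0^1$ is normed by $\|\nabla u\|$, and $\|\cdot\|_{-1}$ is the dual norm. The pairing $\langle\cdot,\cdot\rangle$ and the dot product are bilinear.

For real $f\in H^{-1}(\Omega)$, the function $G_f(z)=\langle f,u_0(z)\rangle$ is holomorphic for $\operatorname{Im}z>0$, with $\operatorname{Im}G_f\le0$. It therefore has finite boundary values

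$$
G_f(a+i0)=m_f(a)-i\gamma_f(a),\qquad\gamma_f(a)\ge0,
$$

for almost every $a$. The number $\gamma_f(a)$ is the power absorbed by the homogenized medium in the limit of zero loss. By polarization, $\langle g,u_0(a+i0)\rangle:=\lim_{\delta\downarrow0}\langle g,u_0(a+i\delta)\rangle$ also exists almost everywhere for each $g$.

**Theorem 1 (the lossless limit).** *Let $f\in H^{-1}(\Omega)$ be real, and let $a$ be uniformly distributed on a set $S\subset(-\infty,0)$ with $0<|S|<\infty$. As $\varepsilon\to0$,*

$$
\langle f,u_\varepsilon(a)\rangle\longrightarrow m_f(a)+\gamma_f(a)X\quad\text{in law},
$$

*where $X$ is a standard Cauchy variable independent of $a$. Moreover:*

*(a) If $\gamma_f=0$ a.e. on $S$, then $\langle g,u_\varepsilon(a)\rangle\to\langle g,u_0(a+i0)\rangle$ in measure on $S$, for every $g\in H^{-1}(\Omega)$.*

*(b) For every sequence $\varepsilon_n\to0$ and almost every $a$ with $\gamma_f(a)>0$, the numbers $\langle f,u_{\varepsilon_n}(a)\rangle$ are dense in $\mathbb R$.*

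We say that *homogenization holds* on an interval $I\subset(-\infty,0)$ if, for all $f,g\in H^{-1}(\Omega)$, the functions $a\mapsto\langle g,u_\varepsilon(a)\rangle$ converge in measure on bounded subsets of $I$. By Theorem 1, this is equivalent to $\gamma_f=0$ a.e. on $I$ for every real $f$. Convergence at every contrast is impossible on intervals of the bulk spectrum (Section 8).

**Theorem 2 (which contrasts).** *Fix an inclusion.*

*(a) Let $I\subset(-\infty,0)$ be an open interval. Homogenization holds on $I$ in every domain if and only if almost every $a\in I$ is definite.*

*(b) Let $\Omega$ be of class $C^2$ and let $I$ be a compact interval of definite contrasts. For $f,g\in L^2(\Omega)$, $t>0$ and $0<\varepsilon<1/2$,*

$$
\big|\{a\in I:\ |\langle g,u_\varepsilon-u_0\rangle|>t\}\big|\le\frac{C\varepsilon}{t}\,\|f\|\,\|g\|, \tag{2}
$$

$$
\big|\{a\in I:\ \|u_\varepsilon-u_0\|>t\}\big|\le\frac{C}{t}\,\|f\|\times\begin{cases}\sqrt{\varepsilon|\log\varepsilon|},&d=2,\\ 1,&d=3.\end{cases} \tag{3}
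$$

*Here $C=C(\Omega,\omega,I)$.*

For spherical inclusions $A^*$ is scalar, so homogenization holds on the whole negative axis in every domain. By Borel–Cantelli, (2) gives convergence at almost every fixed definite contrast along any summable sequence $\varepsilon_n$. In the plane, (3) gives $u_{2^{-n}}(a)\to u_0(a)$ in $L^2(\Omega)$ for almost every definite $a$.

Call $\Omega$ *universal* if homogenization holds on $(-\infty,0)$ for every inclusion.

**Theorem 3 (which domains).**

*(a) Every ellipsoid is universal.*

*(b) No convex polytope is universal.*

*(c) Let $\Omega\subset\mathbb R^2$ be convex, with $C^\infty$ boundary of positive curvature. Then $\Omega$ is universal if and only if it is an ellipse. If it is not an ellipse, there are an elliptical inclusion and an open interval $I$ such that, for $f=1$ and almost every $a\in I$, the sequence $\int_\Omega u_{1/n}(a)\,dx$ is dense in $\mathbb R$.*

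Thus the validity of effective medium theory for a lossless hyperbolic composite depends on the global shape of the sample. I do not prove the analogue of (c) for $d\ge3$.

For the last result, put $\sigma_{\rm bulk}=\sigma(T(\mathbb R^d,\omega+\mathbb Z^d))$. A *boundary model* of $\Omega$ is a pair $(\mathbb H,\Lambda)$ obtained as follows. For some $\varepsilon_n\to0$ and $k_n\in\mathbb Z^d$, the domains $O_n=\varepsilon_n^{-1}\Omega-k_n$ converge locally to an open half-space $\mathbb H$, and the sets $\{k:k+\overline Y\subset O_n\}$ eventually agree with $\Lambda\subset\mathbb Z^d$ on each bounded set. So $\Lambda$ lists the cells in $\mathbb H$, possibly omitting some that touch $\partial\mathbb H$.

**Theorem 4 (the limit spectrum).** *If $\Omega$ is of class $C^2$, then*

$$
\sigma_\infty=\sigma_{\rm bulk}\ \cup\ \overline{\bigcup_{(\mathbb H,\Lambda)}\sigma\big(T(\mathbb H,\omega+\Lambda)\big)},
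$$

*where the union runs over the boundary models. If $L_\varepsilon(a)u=0$ with $\lambda$ in a compact set $J\subset(0,1)\setminus\sigma_{\rm bulk}$, then for all $R>0$,*

$$
\int_{\operatorname{dist}(x,\partial\Omega)>R\varepsilon}|\nabla u|^2\le\frac{C(\Omega,\omega,J)}R\int_\Omega|\nabla u|^2. \tag{4}
$$

## 2. Preliminaries

We use two known facts.

**(F1)** ([13] and [5, §§3, 4.2, 4.4].) Let $D$ be a finite union of rescaled inclusions with disjoint closures. Let $P$ be the projection onto gradients, either in $\mathbb R^d$ or in a surrounding domain with Dirichlet, Neumann or periodic conditions. On $L^2(D)^d$, the operator $1_DP1_D$ equals $0$ on $(\nabla H^1(D))^\perp$ and $1$ on $\nabla H_0^1(D)$. It equals $\frac12$ plus a compact operator on the remaining summand $\mathcal B(D)$, the gradients of harmonic functions. Its nonzero spectrum is that of $P1_DP$, with multiplicities.

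**(F2)** ([5, §5.2].) If $\operatorname{Im}a>0$, then $u_\varepsilon(a)\rightharpoonup u_0(a)$ in $H_0^1(\Omega)$.

Testing the cell problem with the conjugate corrector gives

$$
\operatorname{Im}(A^*(a)\xi\cdot\bar\xi)=\operatorname{Im}a\int_\omega|E_\xi|^2.
$$

The integral is positive for $\xi\ne0$. Otherwise $AE_\xi=E_\xi$ would be periodic, divergence free and curl free. It would then be constant, and zero on $\omega$.

So $L_0(a)$ is invertible and $\det A^*(a)\neq0$ when $\operatorname{Im}a>0$. In particular, $\det A^*$ has only countably many zeros in the connected set $\mathbb C\setminus\Sigma$.

Let $I\subset(-\infty,0)\setminus\Sigma$ be a compact interval, $a\in I$ and $0<\delta\le1$. For $f\in H^{-1}$, possibly complex, put $u=L_0(a+i\delta)^{-1}f$ and $N_\delta(f,a)=\delta^{1/2}\|\nabla u\|$. Uniformly in these parameters,

$$
\operatorname{Im}\langle f,\bar u\rangle\asymp N_\delta(f,a)^2. \tag{5}
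$$

For real $f$, the left side is $-\operatorname{Im}G_f(a+i\delta)$. This nonnegative harmonic function dominates the Poisson integral of its values on the line $\operatorname{Im}z=\delta$. Evaluating at $2i$, and then applying Fatou's lemma, we get

$$
\int_IN_\delta(f,a)^2\,da\le C\|f\|_{-1}^2,\qquad\int_I\gamma_f\,da\le C\|f\|_{-1}^2. \tag{6}
$$

The first bound extends to complex $f$ by taking real and imaginary parts.

The next lemma, a form of the Maxwell Garnett formula, supplies hyperbolic contrasts.

**Lemma 5.** *Let $p$ be a unit vector and $\kappa\in\mathbb R$. Then $\mathrm{Id}-\kappa\,p\otimes p$ is a limit of matrices $A^*(a)$ with $\omega$ an ellipsoid and $a\in(-\infty,0)\setminus\Sigma$.*

*Proof.* We may assume $\kappa\ne0,d$. Let $\omega$ be a fixed prolate spheroid with long axis $p$, scaled by a small factor $\rho$ and centred in $Y$. On $L^2(\omega)^d$, let $B$ and $B_0$ be the periodic and whole-space operators of (F1). Let $\Pi$ be the orthogonal projection onto constant fields. The cell problem reads $(\lambda-B)(1_\omega E_\xi)=\lambda1_\omega\xi$, so

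$$
A^*=\mathrm{Id}-|\omega|\,\Pi(\lambda-B)^{-1}\Pi.
$$

After rescaling, $B_0$ does not depend on $\rho$. The Newtonian potential of an ellipsoid is quadratic inside it, so $B_0$ commutes with $\Pi$. On constants, $B_0$ is the classical depolarization matrix. For a prolate spheroid, $p$ is an eigenvector of this matrix with a simple eigenvalue $\lambda_0\in(0,\frac12)$. By (F1), $\lambda_0$ is isolated in $\sigma(B_0)$.

The kernel of $B-B_0$ is $\nabla^2g(x-y)$, where $g$ is the difference of the periodic and free Green functions. Near $0$ we have $\Delta g=-1$, and cubic symmetry gives $\nabla^2g(0)=-\mathrm{Id}/d$. Hence, in operator norm,

$$
B=B_1+O(\rho|\omega|),\qquad B_1=B_0-\frac{|\omega|}d\Pi.
$$

Take $\lambda=\lambda_0+|\omega|(1/\kappa-1/d)$. Then $(\lambda-B_1)^{-1}=O(1/|\omega|)$. This inverse equals $\kappa/|\omega|$ on $p$, and is $O(1)$ on constants orthogonal to $p$. A Neumann series shows that $\lambda-B$ is invertible for small $\rho$, and that $A^*=\mathrm{Id}-\kappa\,p\otimes p+O(\rho)$. ∎

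## 3. The Cauchy law

The use of characteristic functions below comes from the value distribution theory of Herglotz functions [1, 15].

**Proof of Theorem 1.** Put $G_\varepsilon(z)=\langle f,u_\varepsilon(z)\rangle$. For $t>0$, the functions $e^{-itG_\varepsilon}$ are holomorphic and bounded by $1$ in the upper half-plane. By (F2), they converge pointwise to $e^{-itG_f}$.

All these functions are Poisson integrals of their boundary values, and the Poisson kernels span a dense subspace of $L^1(\mathbb R)$. So the boundary values converge weak-$*$ in $L^\infty$. Since $G_\varepsilon(a)$ is real almost everywhere, conjugation handles $t<0$. Thus

$$
\int\phi\,e^{-itG_\varepsilon}\,da\longrightarrow\int\phi\,e^{-itm_f-|t|\gamma_f}\,da\qquad(\phi\in L^1,\ t\in\mathbb R).
$$

Taking $\phi=1_S/|S|$ and applying Lévy's continuity theorem proves the first assertion. Taking $\phi=e^{itm_f}1_S/|S|$ also gives

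$$
\Delta_\varepsilon(f):=\langle f,L_\varepsilon^{-1}f\rangle-m_f\longrightarrow\gamma_fX\quad\text{in law}.
$$

(a) We may take $g$ real. For almost every $a$, the map $h\mapsto\gamma_h(a)$ is a nonnegative quadratic form on the real span of $f$ and $g$. Where $\gamma_f=0$, its cross term vanishes. There $\langle g,u_0(a+i0)\rangle$ is real and $\gamma_{f+\tau g}=\tau^2\gamma_g$. Therefore, on $S$,

$$
2\big(\langle g,u_\varepsilon\rangle-\langle g,u_0(a+i0)\rangle\big)=\tau^{-1}\Delta_\varepsilon(f+\tau g)-\tau^{-1}\Delta_\varepsilon(f)-\tau\Delta_\varepsilon(g).
$$

For fixed $\tau>0$, the three terms converge in law to $\tau\gamma_gX$, $0$ and $\tau\gamma_gX$. Let $\varepsilon\to0$ and then $\tau\to0$.

(b) Fix an open interval $J$ with rational endpoints. Consider the set of $a$ such that $\gamma_f(a)>0$ and $G_{\varepsilon_n}(a)\notin J$ for all $n$. If it had positive measure, we could apply the first assertion to a bounded part of it. The limit law would give $J$ positive mass, while all the approximating laws give it zero mass. This is impossible for an open set. Now take the union over $J$. ∎

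**Sufficiency in Theorem 2(a).** At a definite contrast $L_0(a)$ is invertible, so $N_\delta(f,a)\to0$. By (5), $\gamma_f(a)=0$. ∎

**Proof of Theorem 3(a).** We use the classical polynomial invariance of ellipsoids (see [3]). Write $\Omega=\{q>0\}$ with $q$ quadratic. The map $p\mapsto L_0(a)(qp)$ sends the polynomials of degree at most $n$ into themselves. It is injective for $\operatorname{Im}a>0$, so its determinant has only countably many zeros in $\mathbb C\setminus\Sigma$.

For a real polynomial source $h$, the function $G_h$ therefore extends meromorphically to $\mathbb C\setminus\Sigma$ and is real on the real axis. So $\gamma_h=0$ a.e. For any real $f\in H^{-1}$, it follows that $\gamma_f=\gamma_{f-h}$ a.e. Polynomials are dense in $H^{-1}$, so (6) gives $\gamma_f=0$ a.e. ∎

## 4. Absorption without loss

We bound the absorption from below by duality, in the spirit of [14]. Fix $a\in(-\infty,0)\setminus\Sigma$. Suppose that $\varphi_\delta\in H_0^1$ and $g\in H^{-1}$ satisfy

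$$
\|\nabla\varphi_\delta\|\le C\delta^{-1/2},\qquad\|L_0(a)\varphi_\delta-g\|_{-1}\le C\delta^{1/2}. \tag{7}
$$

Let $u=L_0(a+i\delta)^{-1}h$. Testing this equation with $\varphi_\delta$ and using $A^*(a+i\delta)=A^*(a)+O(\delta)$ gives

$$
|\langle h,\varphi_\delta\rangle-\langle g,u\rangle|\le CN_\delta(h,a). \tag{8}
$$

### 4.1. Edges

**Proposition 6.** *Suppose that near a boundary point, taken as the origin, $\Omega$ is the wedge $\{n_1\cdot x>0,\ n_2\cdot x>0\}$. Let $a_0\in(-\infty,0)\setminus\Sigma$. Suppose that the quadratic form of $A^*(a_0)$ is negative at $n_1$ and $n_2$, and positive at $n_1+n_2$. Then homogenization fails on every open interval containing $a_0$.*

*Proof.* We use a logarithmically oscillating wave, similar to those at plasmonic corners [4]. Let $I$ be a short compact interval around $a_0$, and let $a\in I$.

The form $A^*(a)$ vanishes at $n_1+\tau_\pm n_2$ for two numbers $0<\tau_-<1<\tau_+$. Put $\ell_\pm=(n_1+\tau_\pm n_2)\cdot x$. Complete these by linear coordinates $z\in\mathbb R^{d-2}$ whose gradients are $A^*(a)$-orthogonal to $n_1$ and $n_2$, and which depend smoothly on $a$. Then

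$$
L_0(a)=b\,\partial_{\ell_+}\partial_{\ell_-}+L',
$$

where $b\ne0$ is real and $L'$ is a real operator in $z$ alone. With $\mu=\tau_+/\tau_-$, the wedge is $\{\ell_-<\ell_+<\mu\ell_-\}$.

Put $\nu=2\pi/\log\mu$ and $w=\ell_+^{i\nu}-\ell_-^{i\nu}$. This function vanishes on both faces. Choose smooth real cutoffs $\zeta(\ell_-)$ and $\eta(z)$ with small supports, equal to $1$ near $0$. If $d=2$, omit $z$ and $\eta$. Set $\varphi=\zeta\eta w$. In $\Omega$,

$$
h_a:=L_0(a)\varphi=ib\nu\,\zeta'\eta\,\ell_+^{i\nu-1}+\zeta w\,L'\eta
$$

is bounded. Its second term contributes a real number to $\int h_a\bar\varphi$. For the first term, note that

$$
\int_{\ell_-}^{\mu\ell_-}i\nu\,\ell_+^{i\nu-1}\,\bar w\,d\ell_+=2\pi i,\qquad\int_0^\infty\zeta\zeta'=-\frac12.
$$

Hence $\operatorname{Im}\int_\Omega h_a\bar\varphi\ne0$.

Take a smooth $\vartheta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\vartheta_\delta=\vartheta(-\delta\log\ell_-)$ and $\varphi_\delta=\vartheta_\delta\bar\varphi\in H_0^1$. We have $|\nabla\varphi_\delta|\le C/\ell_-$, with support in $\ell_-\ge e^{-2/\delta}$. So $\|\nabla\varphi_\delta\|^2\le C/\delta$.

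The function $L_0(a)\varphi_\delta-\vartheta_\delta\bar h_a$ is $O(\delta\ell_-^{-2})$, with support in the same set. By Hardy's inequality, its $H^{-1}$ norm is $O(\delta^{1/2})$. Also, $\|(1-\vartheta_\delta)h_a\|$ is exponentially small. Thus (7) holds with $g=\bar h_a$.

Take imaginary parts in (8) with $h=h_a$, and use (5). This gives

$$
\liminf_{\delta\to0}N_\delta(h_a,a)>0\qquad\text{for every }a\in I. \tag{9}
$$

Suppose that homogenization holds on $I$. For each fixed $f$, (5) gives $N_\delta(f,\cdot)\to0$ almost everywhere. By (6), this convergence also holds in $L^1(I)$.

The map $a\mapsto h_a\in L^2(\Omega)$ is smooth, because derivatives in $a$ produce only bounded factors and powers of $\log\ell_\pm$. So we can write $h_a=\sum_ne^{ina}f_n$ on $I$, with $\sum\|f_n\|<\infty$. By (6) and dominated convergence,

$$
\int_IN_\delta(h_a,a)\,da\le\sum_n\int_IN_\delta(f_n,a)\,da\longrightarrow0.
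$$

By Fatou's lemma, this contradicts (9). ∎

**Necessity in Theorem 2(a).** If the definite contrasts do not have full measure in $I$, then $I$ contains a hyperbolic $a_0$. Choose vectors $e$ and $e'$ on which $A^*(a_0)$ is positive and negative respectively. Put $n_{1,2}=e\pm Me'$ with $M$ large, and apply Proposition 6 to a polytope with this edge. ∎

**Proof of Theorem 3(b).** Let $n_1,n_2$ be the inner normals of two facets that meet in a face of dimension $d-2$. Choose a unit vector $p$ in their span, orthogonal to $n_1+n_2$. For large $\kappa$, the matrix $\mathrm{Id}-\kappa\,p\otimes p$ satisfies the three strict inequalities of Proposition 6. Now apply Lemma 5. ∎

### 4.2. Parallelograms

A real $2\times2$ symmetric matrix with eigenvalues of both signs has the form $c(v\otimes w+w\otimes v)$, with $c\ne0$ and $v,w$ independent. The directions of $v$ and $w$ are its *characteristic directions*.

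**Proposition 7.** *Let $\Omega\subset\mathbb R^2$ be smooth and strictly convex, and let $a$ be hyperbolic. Suppose that a parallelogram $Q$ inscribed in $\partial\Omega$ has its sides in the characteristic directions of $A^*(a)$. Then $\liminf_{\delta\to0}N_\delta(1,a)>0$.*

*Proof.* Choose affine coordinates in which $Q=(0,1)^2$. Then $L_0(a)$ is a multiple of $\partial_x\partial_y$. Let $\ell_1,\dots,\ell_4$ be $x,\ y,\ 1-x,\ 1-y$, with cyclic indices.

By strict convexity, at each point of $\partial\Omega$ other than a vertex, exactly one $\ell_k$ is negative and the others are positive. At the vertex $\ell_k=\ell_{k+1}=0$, both functions have simple zeros along $\partial\Omega$, and they have opposite signs nearby. We can therefore choose smooth positive functions $p_k$ on $\overline\Omega$ such that

$$
p_k\ell_k+p_{k+1}\ell_{k+1}=0\quad\text{on }\partial\Omega\text{ near that vertex}.
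$$

Take a smooth $\vartheta$ with $\vartheta=1$ on $(-\infty,-1]$ and $\vartheta(t)+\vartheta(-t)=1$. Set

$$
\varphi_\delta=1-\sum_{k=1}^4\vartheta(p_k\ell_k/\delta).
$$

For small $\delta$, this vanishes on $\partial\Omega$. Moreover, $\|\nabla\varphi_\delta\|^2\le C/\delta$, and $\varphi_\delta\to1_Q$ boundedly almost everywhere.

The function

$$
\partial_y\vartheta(p_1x/\delta)=\vartheta'(p_1x/\delta)\,\frac x\delta\,\partial_yp_1
$$

is bounded and supported in a set of area $O(\delta)$. Its $x$-derivative is therefore $O(\delta^{1/2})$ in $H^{-1}$. The other three terms are treated in the same way. So (7) holds with $g=0$, and (8) with $h=1$ gives $|Q|\le C\liminf N_\delta(1,a)$. ∎

## 5. A characterization of ellipses

The sides of a parallelogram inscribed in an ellipse have conjugate directions. So the pairs of side directions form only a curve. The next proposition gives the converse. For centrally symmetric bodies, a closely related characterization by the covariogram is due to Meyer, Reisner and Schmuckenschläger [6]. We assume no symmetry.

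**Proposition 8.** *Let $\Omega\subset\mathbb R^2$ be convex, with $C^\infty$ boundary of positive curvature. Suppose that the set of pairs of side directions of its inscribed parallelograms has empty interior in $\mathbb{RP}^1\times\mathbb{RP}^1$. Then $\Omega$ is an ellipse.*

*Proof.* **Step 1: a moving frame.** The difference body $\mathcal D=\overline\Omega-\overline\Omega$ is also smooth with positive curvature. A vector $v\in\partial\mathcal D$ is the longest chord vector of $\Omega$ in its direction.

Let $w=w(v)$ join the two points of $\partial\Omega$ whose tangents are parallel to $v$, oriented so that $\det(v,w)>0$. Then $w\in\partial\mathcal D$, and the tangent to $\partial\mathcal D$ at $w$ is parallel to $v$. So $v\mapsto w$ is an orientation-preserving diffeomorphism of $\partial\mathcal D$.

Chord length is a concave function of the transverse coordinate and vanishes at both ends. Hence, for $0<s<1$, there are exactly two chords with vector $sv$. They depend smoothly on $(s,v)$ and are opposite sides of an inscribed parallelogram. Its other side tends to $w$ as $s\to0$.

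Suppose that, for some $v$, the direction of this other side varied with $s$. The intermediate value theorem, applied for all nearby $v$, would then give an open set of direction pairs. So the other side equals $\psi(s,v)w$, where $0<\psi<1$ and $\psi_s<0$.

Exchanging the roles of the two sides gives $w(w(v))=-v$. Thus the tangent to $\partial\mathcal D$ at $v$ is parallel to $w$. We can therefore parametrize $\partial\mathcal D$ by $\theta\in\mathbb R$ so that

$$
v'=w,\qquad w'=-rv,\qquad r=r(\theta)>0.
$$

Define $\tilde\theta(\theta)$ smoothly by $v(\tilde\theta)=w(\theta)$, so that $w(\tilde\theta)=-v(\theta)$. Differentiating these two relations gives $\tilde\theta'=r$ and $r(\tilde\theta)=1/r(\theta)$. Consequently $r'(\tilde\theta)=-r'(\theta)/r(\theta)^3$. In summary,

$$
\theta\mapsto\tilde\theta\quad\text{replaces }r\text{ by }1/r\text{ and preserves }r'^2/r^3. \tag{10}
$$

**Step 2: equations for the centre.** Let $c(s,\theta)$ be the centre of the parallelogram, and write

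$$
2c_s=\alpha v+\beta\psi_sw,\qquad2c_\theta=\alpha_1v+\beta_1w.
$$

Each vertex $c+\frac12(\sigma sv+\tau\psi w)$, with $\sigma,\tau=\pm1$, lies on the curve $\partial\Omega$. Its two partial derivatives are therefore parallel:

$$
(\alpha+\sigma)(\beta_1+\sigma s+\tau\psi_\theta)=\psi_s(\beta+\tau)(\alpha_1-\tau r\psi).
$$

The coefficients of $\sigma\tau$, $\sigma$ and $\tau$ give $\psi_\theta=0$, $\beta_1=-s\alpha$ and $\alpha_1=r\psi\beta$. The constant term and the identity $c_{s\theta}=c_{\theta s}$ then give

$$
s(1-\alpha^2)=-r\psi\psi_s(1-\beta^2),\qquad
\alpha_\theta=r(\psi\beta_s+2\psi_s\beta),\qquad
\psi_s\beta_\theta=-s\alpha_s-2\alpha. \tag{11}
$$

**Step 3: thin parallelograms.** Use affine coordinates $(x,y)$ along $(v,w)$. Near either point of tangency, the Morse lemma parametrizes $\partial\Omega$ as $(x(t),y_0\pm t^2)$ with $x'(0)>0$, smoothly in $\theta$. The signed chord length $s=x(t)-x(-t)$ is an odd local diffeomorphism. Hence $c$ and $\psi$ extend smoothly and evenly across $s=0$, and $\psi=1-ms^2/2+O(s^4)$ with a constant $m>0$. We may thus write

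$$
\alpha=ps+O(s^3),\qquad\beta=q+q_1s^2+O(s^4),\qquad-\psi\psi_s=ms\big(1+ks^2+O(s^4)\big).
$$

Here $k$ is constant, and $p,q,q_1$ are smooth functions of $\theta$. Substitution in (11) yields

$$
mr(1-q^2)=1,\qquad p^2=2mrqq_1-k,\qquad p'=2r(q_1-mq),\qquad mq'=3p.
$$

Eliminating $q_1$ gives $p^2-mqp'=2m(mr-1)-k$. Eliminating $p$ then gives, for a constant $k_0$,

$$
q^2=1-\frac1{mr},\qquad4m(q'^2-3qq'')=72mr-k_0. \tag{12}
$$

**Step 4: $r$ is constant.** Suppose that $r'\ne0$ on some interval. Then $q\ne0$ there, by the first equation of (12). Regard $h=r'^2/r^3$ as a function of $r$. That equation gives

$$
4mq'^2=\frac h{mr-1},\qquad4mqq''=r(mr-1)\frac d{dr}\Big(\frac h{mr-1}\Big).
$$

The second equation of (12) becomes

$$
3r\frac{dh}{dr}-\frac{3mr+1}{mr-1}\,h=k_0-72mr. \tag{13}
$$

The same equation holds on the image of the interval under $\theta\mapsto\tilde\theta$. By (10), this means

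$$
-3r\frac{dh}{dr}-\frac{3m+r}{m-r}\,h=k_0-\frac{72m}r.
$$

Adding the two equations, we obtain

$$
\Big(\frac{3mr+1}{mr-1}+\frac{3m+r}{m-r}\Big)h=72m\Big(r+\frac1r\Big)-2k_0.
$$

The bracket on the left tends to $2$ as $r\to\infty$. So $h$ is the restriction of a rational function which is $36mr+O(1)$ at infinity. Equation (13) must then hold as an identity of rational functions. But its left side is $O(1)$ at infinity, and its right side is unbounded. This contradiction shows that $r$ is constant.

**Step 5: conclusion.** By (10), $r=1$. So $v''=-v$, and $\mathcal D$ is an ellipse. By (12), $q$ is constant. Step 2 gives $2c_\theta(0,\theta)=qv$.

The point $c(0,\theta)$ is the midpoint of the two boundary points with tangent parallel to $v$. It is unchanged under $\theta\mapsto\theta+\pi$, whereas $v$ changes sign. Hence $q=0$, and this midpoint is constant. So $\overline\Omega$ is centrally symmetric, and is a translate of $\frac12\mathcal D$. ∎

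**Proof of Theorem 3(c).** Ellipses are universal by (a). Suppose that $\Omega$ is not an ellipse. By Proposition 8, there is a nonempty open cone of indefinite matrices whose characteristic directions are the side directions of an inscribed parallelogram.

Every indefinite $2\times2$ matrix is a positive multiple of some $\mathrm{Id}-\kappa\,p\otimes p$. Lemma 5 therefore gives an elliptical inclusion and an open interval $I$ on which $A^*(a)$ lies in this cone. By Proposition 7 and (5), $\gamma_1>0$ almost everywhere on $I$. Apply Theorem 1(b). ∎

## 6. Rates

From now on $\Omega$ is of class $C^2$. Put $\Omega_t=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<t\}$ and $\mathcal L=\Omega_{(d+5)\varepsilon}$. We use the standard strip inequality

$$
\|h\|^2_{L^2(\Omega_t)}\le Ct\,\|h\|\,\|h\|_{H^1}. \tag{14}
$$

Let $S_\varepsilon$ be a standard mollifier of radius $\varepsilon$. Let $0\le\eta_\varepsilon\le1$ vanish on $\Omega_{(d+2)\varepsilon}$, equal $1$ on $\Omega\setminus\Omega_{(d+3)\varepsilon}$, and satisfy $|\nabla\eta_\varepsilon|\le C/\varepsilon$. For $\Psi\in H^1(\Omega)^d$, define

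$$
F=S_\varepsilon(\eta_\varepsilon\Psi),\qquad K_\varepsilon\Psi=\varepsilon\chi(x/\varepsilon)\cdot F\in H^1_0(\Omega).
$$

The following is the usual two-scale computation (compare [16, Ch. 3]). It needs no ellipticity, and $\Psi$ need not be a gradient.

**Lemma 9.** *Locally uniformly in $a\in\mathbb C\setminus\Sigma$, we have $\|K_\varepsilon\Psi\|\le C\varepsilon\|\Psi\|$ and $\|\nabla K_\varepsilon\Psi\|_{L^2(\Omega_t)}\le C\|\Psi\|_{L^2(\Omega_{t+\varepsilon})}$ for all $t>0$. Moreover, for $\varphi\in H_0^1(\Omega)$,*

$$
\Big|\int\big[A_\varepsilon(\Psi+\nabla K_\varepsilon\Psi)-A^*\Psi\big]\cdot\nabla\varphi\Big|\le C\varepsilon\|\nabla\Psi\|\,\|\nabla\varphi\|+C\|\Psi\|_{L^2(\mathcal L)}\|\nabla\varphi\|_{L^2(\mathcal L)}.
$$

*Proof.* For periodic $h$, Cauchy–Schwarz gives $\|h(\cdot/\varepsilon)S_\varepsilon\phi\|\le C\|h\|_{L^2(Y)}\|\phi\|$. The same holds with $\varepsilon\nabla S_\varepsilon$ in place of $S_\varepsilon$, and both bounds are local up to distance $\varepsilon$. This proves the first two estimates.

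On the support of $F$ we have $A_\varepsilon=A(x/\varepsilon)$. So the bracket in the third estimate equals

$$
(A_\varepsilon-A^*)(\Psi-F)+b(x/\varepsilon)F+\varepsilon\sum_j(A\chi_j)(x/\varepsilon)\nabla F_j,\qquad b\xi:=AE_\xi-A^*\xi.
$$

The columns of $b$ are periodic, divergence free and of mean zero. Hence $b_{ij}=\sum_k\partial_k\phi_{kij}$, with periodic $H^1$ functions $\phi_{kij}=-\phi_{ikj}$. By this antisymmetry, the middle term contributes

$$
-\varepsilon\sum_{i,j,k}\int\phi_{kij}(x/\varepsilon)\,\partial_kF_j\,\partial_i\varphi.
$$

Now $\varepsilon\nabla F=\varepsilon S_\varepsilon(\eta_\varepsilon\nabla\Psi)+S_\varepsilon(\varepsilon\nabla\eta_\varepsilon\otimes\Psi)$, and the last term is supported in $\mathcal L$. The mollifier bound therefore controls both terms containing $\nabla F$. Finally, the $L^2$ norm of $\Psi-F$ is at most $C\varepsilon\|\nabla\Psi\|$ outside $\Omega_{(d+4)\varepsilon}$, and at most $C\|\Psi\|_{L^2(\mathcal L)}$ inside it. ∎

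We replace the missing energy estimate by a weak-type estimate in the contrast. For a function $F$ on $I$ with values in a Hilbert space, write

$$
[F]=\sup_{t>0}\,t\,|\{a\in I:|F(a)|>t\}|.
$$

A union bound with thresholds proportional to $[F_n]^{1/2}$ gives

$$
\Big[\sum F_n\Big]^{1/2}\le\sum[F_n]^{1/2}. \tag{15}
$$

We also use the weak $(1,1)$ inequality for the Hilbert transform with values in a Hilbert space [17, Ch. II, §5]. For points $\lambda_k$ in a compact countable set, it gives

$$
\Big|\Big\{\lambda\in\mathbb R:\Big|\sum_k\frac{c_k}{\lambda-\lambda_k}\Big|>t\Big\}\Big|\le\frac Ct\sum_k|c_k|, \tag{16}
$$

with an absolute constant. To pass from functions to point masses, mollify the masses and use Fatou's lemma.

**Lemma 10.** *Let $I\subset(-\infty,0)\setminus\{-1\}$ be a compact interval, and let $h,h'\in H^{-1}$ be independent of $a$. Then*

$$
[\langle h',L_\varepsilon^{-1}h\rangle]\le C\|h\|_{-1}\|h'\|_{-1},\qquad\big[\,\|L_\varepsilon^{-1}h\|\,\big]\le CM_\varepsilon\|h\|_{-1}.
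$$

*The first bound holds in every dimension. In the second, $M_\varepsilon=|\log\varepsilon|^{1/2}$ if $d=2$, and $M_\varepsilon=\varepsilon^{-1/2}$ if $d=3$.*

*Proof.* The spectrum of $T_\varepsilon$ is countable. So $H^1_0$ has a real orthonormal basis $\phi_k$ with $T_\varepsilon\nabla\phi_k=\lambda_k\nabla\phi_k$, and

$$
L_\varepsilon(a)^{-1}h=\lambda\sum_k\frac{\langle h,\phi_k\rangle}{\lambda-\lambda_k}\,\phi_k. \tag{17}
$$

The map $a\mapsto\lambda$ is bi-Lipschitz on $I$. The first bound follows from (16) and Cauchy–Schwarz.

Let $J\subset(0,1)\setminus\{\frac12\}$ be a compact neighbourhood of $\lambda(I)$. We claim that at most $C\varepsilon^{-d}$ of the $\lambda_k$ lie in $J$.

Let $E\in\mathcal B(\omega_\varepsilon)$, with restrictions $E_j$ to the individual inclusions. Let $P_j^D$ and $P_j^N$ project onto $\nabla H_0^1$ and $\nabla H^1$ of the corresponding cell. Comparing the ranges of the projections gives

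$$
\sum_j\|P_j^DE_j\|^2\le\|P_\Omega E\|^2\le\sum_j\|P_j^NE_j\|^2.
$$

Fix $0<\eta<\operatorname{dist}(J,\frac12)$. By (F1) and scaling, a fixed finite number of linear conditions on each $E_j$ ensures that both outer sums lie within $\eta\|E\|^2$ of $\frac12\|E\|^2$. The min–max principle proves the claim.

The $k$-th Dirichlet eigenvalue of $-\Delta$ in $\Omega$ is at least $ck^{2/d}$. So Ky Fan's inequality gives

$$
\sum_{\lambda_k\in J}\|\phi_k\|^2\le C\sum_{k\le C\varepsilon^{-d}}k^{-2/d}\le CM_\varepsilon^2.
$$

Apply (16) in $L^2(\Omega)$ to the terms of (17) with $\lambda_k\in J$, and use Cauchy–Schwarz. The sum of the other terms is bounded in $H_0^1$ by $C\|h\|_{-1}$, uniformly on $I$. ∎

**Proof of Theorem 2(b).** Normalize $\|f\|=\|g\|=1$. By elliptic regularity, $L_0(a):H^2\cap H_0^1\to L^2$ is invertible on $I$. It is then uniformly and holomorphically invertible in a complex neighbourhood $U$ of $I$. For $a\in U$, put

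$$
v_f=L_0^{-1}f,\qquad w_f=v_f+K_\varepsilon\nabla v_f,\qquad r_f=f-L_\varepsilon w_f,
$$

and likewise for $g$. These functions are holomorphic in $a$. Lemma 9 and (14) give $\|\nabla w_g\|\le C$ and $\|\nabla w_g\|_{L^2(\mathcal L)}\le C\varepsilon^{1/2}$. They then give, uniformly in $U$,

$$
\|w_f-v_f\|\le C\varepsilon,\qquad\|r_f\|_{-1}+\|r_g\|_{-1}\le C\varepsilon^{1/2},\qquad|\langle r_f,w_g\rangle|\le C\varepsilon.
$$

Away from resonances we have $u_\varepsilon-u_0=(w_f-v_f)+L_\varepsilon^{-1}r_f$. By the symmetry of $L_\varepsilon$,

$$
\langle g,u_\varepsilon-u_0\rangle=\langle g,w_f-v_f\rangle+\langle r_f,w_g\rangle+\langle r_g,L_\varepsilon^{-1}r_f\rangle.
$$

Cover $I$ by finitely many intervals $|a-a_0|\le\rho$ such that the discs $|a-a_0|\le2\rho$ lie in $U$. On each of them, Cauchy's estimates give

$$
r_f(a)=\sum_{n\ge0}\Big(\frac{a-a_0}\rho\Big)^nr_{f,n},\qquad\|r_{f,n}\|_{-1}\le C2^{-n}\varepsilon^{1/2},
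$$

and the same holds for $r_g$. Apply Lemma 10 to the coefficients and sum using (15). We obtain

$$
[\langle r_g,L_\varepsilon^{-1}r_f\rangle]\le C\varepsilon,\qquad\big[\,\|L_\varepsilon^{-1}r_f\|\,\big]\le C\varepsilon^{1/2}M_\varepsilon.
$$

These bounds prove (2) and (3). ∎

## 7. The limit spectrum

We now prove Theorem 4.

**Step 1: the model spectra lie in $\sigma_\infty$.** Let $O_n=\varepsilon_n^{-1}\Omega-k_n$ converge to $O$, which is either $\mathbb R^d$ or the half-space of a boundary model. Every function in $C_c^\infty(O)$ eventually belongs to $C_c^\infty(O_n)$.

Conversely, a weak limit of gradients of functions in $H_0^1(O_n)$ lies in the range of $P_O$. For $O=\mathbb R^d$, this holds because the limit is curl free. For a half-space, the limit is the gradient of a function vanishing outside $O$, and Hardy's inequality allows us to cut this function off at infinity.

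Hence $P_{O_n}\to P_O$ strongly. The rescaled operators $T_{\varepsilon_n}$ therefore converge strongly to the model operator. Every spectral point of a strong limit of bounded self-adjoint operators is a limit of their spectral points. Since $\sigma_\infty$ is closed, this proves the inclusion $\supset$.

**Step 2: contrasts outside the bulk spectrum are definite.** Let $a<0$. Suppose that there is a real field $E=\xi+\nabla\phi\ne0$, with $\phi$ periodic, such that

$$
\operatorname{div}(AE)=0,\qquad j\cdot\xi=0,\qquad\text{where } j=\int_YAE.
$$

We claim that $\lambda\in\sigma_{\rm bulk}$. Since $d\ge2$, we can write $\xi=te$ with a unit vector $e\perp j$, even if $\xi=0$. Fix $0\ne\zeta\in C_c^\infty(\mathbb R^d)$, and put

$$
\zeta_N=\zeta\exp(iNe\cdot x),\qquad u=\zeta_N\Big(\frac t{iN}+\varepsilon\phi(x/\varepsilon)\Big).
$$

Then $\nabla u=\zeta_NE(x/\varepsilon)+O(N^{-1}+\varepsilon N)$ in $L^2$. An antisymmetric potential, as in Lemma 9, shows that

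$$
\big\|P_{\mathbb R^d}\big(\zeta_N(AE-j)(\cdot/\varepsilon)\big)\big\|\le C\varepsilon N.
$$

Since $e\perp j$, the Fourier transform shows that $P_{\mathbb R^d}(\zeta_Nj)\to0$ as $N\to\infty$. Let $\varepsilon\to0$ and then $N\to\infty$. Then $\|\nabla u\|$ stays bounded below, while $P_{\mathbb R^d}(A(\cdot/\varepsilon)\nabla u)\to0$. By scaling, this proves the claim.

Taking $\xi=0$, we see that $\sigma_{\rm bulk}$ contains all periodic cell eigenvalues in $(0,1)$. By (F1) and closedness, it contains $\frac12$. It also contains $0$ and $1$, with eigenfunctions supported in one phase. If $a\notin\Sigma$ is not definite, the claim applies to $E_\xi$ with $\xi\neq0$ and $A^*\xi\cdot\xi=0$. So every $\lambda\in(0,1)\setminus\sigma_{\rm bulk}$ corresponds to a definite contrast.

**Step 3: eigenfunctions and their fluxes are weakly small.** Let $u$ be real, with $L_\varepsilon(a)u=0$, $\|\nabla u\|=1$ and $\lambda\in J$. In proving (4) we may assume $R\ge10d$ and $R\varepsilon\le\operatorname{diam}\Omega$. Put $\varrho=R\varepsilon+\operatorname{dist}(x,\partial\Omega)$.

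Test the equation for $u$ with $K_\varepsilon\Psi$. Lemma 9 and (14) then give, for all $\Psi\in H^1(\Omega)^d$,

$$
\Big|\int(A_\varepsilon-A^*)\Psi\cdot\nabla u\Big|\le CR^{-1/2}\big(\|\Psi\|+R\varepsilon\|\nabla\Psi\|\big). \tag{18}
$$

By Step 2, we can solve $L_0v=u/\varrho^2$. Hardy's inequality and $H^2$ regularity give

$$
\|\nabla v\|+R\varepsilon\|\nabla^2v\|\le C\|u/\varrho\|.
$$

With $\Psi=\nabla v$, the left side of (18) equals $\|u/\varrho\|^2$. This proves the first estimate below. The second follows from the first and (18), after integrating the $A^*$ term by parts:

$$
\|u/\varrho\|\le CR^{-1/2},\qquad\Big|\int A_\varepsilon\nabla u\cdot\Psi\Big|\le CR^{-1/2}\big(\|\Psi\|+\|\varrho\nabla\Psi\|\big). \tag{19}
$$

**Step 4: localization.** Take a Whitney covering of $\overline\Omega$, stopped at scale $R\varepsilon$, by balls $B_j$ with bounded overlap. The *boundary balls* are centred on $\partial\Omega$ and have radius $R\varepsilon$. The *interior balls* lie at distance at least $R\varepsilon/10$ from $\partial\Omega$. The radius $r_j$ of $B_j$ is comparable to $\varrho$ on $B_j\cap\Omega$. Choose a subordinate partition of unity with $|\nabla^k\zeta_j|\le Cr_j^{-k}$ for $k\le2$, and put $u_j=\zeta_ju$.

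Let $V_j$ be the space of functions in $H^1(B_j)$ that vanish outside $\Omega$. Define

$$
e_j=\sup\Big\{\Big|\int A_\varepsilon\nabla u_j\cdot\nabla\varphi\Big|:\ \varphi\in V_j,\ \|\nabla\varphi\|_{L^2(B_j)}\le1\Big\}.
$$

Choose $\varphi_j\in V_j$ with $\|\nabla\varphi_j\|=e_j$ for which the integral equals $e_j^2$. On interior balls, take $\varphi_j$ of mean zero. For both kinds of ball, Poincaré's inequality gives $\|\varphi_j\|\le Cr_je_j$.

Test the equation for $u$ with $\zeta_j\varphi_j$ and sum over $j$:

$$
\sum_je_j^2=\sum_j\int A_\varepsilon u\,\nabla\zeta_j\cdot\nabla\varphi_j-\int A_\varepsilon\nabla u\cdot\Psi,\qquad\Psi=\sum_j\varphi_j\nabla\zeta_j.
$$

By bounded overlap, $\|\Psi\|+\|\varrho\nabla\Psi\|\le C(\sum e_j^2)^{1/2}$. The two estimates (19) now give

$$
\sum_je_j^2\le C/R.
$$

On an interior ball, $A_\varepsilon=A(x/\varepsilon)$. Since $J$ avoids $\sigma_{\rm bulk}$, it follows that $\|\nabla u_j\|\le Ce_j$. The sum of the interior pieces therefore has energy at most $C/R$. This proves (4).

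For large $R$, the energies of the boundary pieces then add up to at least a fixed $c>0$. So some boundary ball satisfies

$$
u_j\ne0,\qquad e_j\le CR^{-1/2}\|\nabla u_j\|. \tag{20}
$$

**Step 5: passage to a half-space.** Let $\lambda\in\sigma_\infty\setminus\sigma_{\rm bulk}$. Since $\lambda\ne0,\frac12,1$, it is a limit of eigenvalues of operators $T_{\varepsilon_n}$. Fix a large $R$, and choose for each $n$ a ball satisfying (20). Rescale by $1/\varepsilon_n$, and translate by the lattice point nearest to the centre of that ball. A subsequence defines a boundary model $(\mathbb H,\Lambda)$.

In $B(0,4R)$, the rescaled boundaries converge to $\partial\mathbb H$ in $C^1$, and the rescaled inclusions eventually coincide with $\omega+\Lambda$. The latter set lies at positive distance from $\partial\mathbb H$. Hence there are diffeomorphisms $\Phi_n$ of $\mathbb R^d$ that tend to the identity in $C^1$, fix $\omega+\Lambda$ pointwise, and map $\mathbb H$ onto a set agreeing with $O_n$ in $B(0,3R)$.

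Let $v_n\in H_0^1(\mathbb H)$ be the rescaled $u_j$ composed with $\Phi_n$. A change of variables in (20) gives, uniformly in $\varphi\in C_c^\infty(\mathbb H)$,

$$
\Big|\int\big(1-\lambda^{-1}1_{\omega+\Lambda}\big)\nabla v_n\cdot\nabla\varphi\Big|\le\big(CR^{-1/2}+o(1)\big)\|\nabla v_n\|\,\|\nabla\varphi\|.
$$

By self-adjointness, $\operatorname{dist}\big(\lambda,\sigma(T(\mathbb H,\omega+\Lambda))\big)\le CR^{-1/2}$. Since $R$ is arbitrarily large, Theorem 4 follows. ∎

## 8. Scope of the convergence results

**Exceptional contrasts are unavoidable.** Let $I$ be an open interval of negative contrasts with $\lambda(I)\subset\sigma_{\rm bulk}$. By Step 2 above, any interval of hyperbolic contrasts has this property. Fix a sequence $\varepsilon_n\to0$.

By Baire's theorem, there is a real $f\in L^2$ that is not orthogonal to any of the countably many basis functions in (17) for $\varepsilon=\varepsilon_n$. Every resonance in $I\setminus\{-1\}$ is then a pole of $\langle f,u_{\varepsilon_n}\rangle$. By Step 1, these poles are dense in $I$, even after discarding finitely many $n$. So $\langle f,u_{\varepsilon_n}(a)\rangle$ is unbounded in $n$ for a residual set of $a\in I$. Convergence in measure cannot be replaced by convergence at every nonresonant contrast, even in an ellipsoid.

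**Definite contrasts can fill intervals of the limit spectrum.** Let $\omega$ be a ball of small radius $\rho$, so that almost every contrast is definite. Let $\Gamma$ be the fundamental solution of $\Delta$, and put $D=\omega+\mathbb Z^d$. The operator $1_DP_{\mathbb R^d}1_D$ is a convolution on $\ell^2(\mathbb Z^d;L^2(\omega)^d)$. In the notation of Lemma 5, Taylor expansion of its kernel shows that its symbol is

$$
B_0+|\omega|M(\eta)\Pi+O(\rho|\omega|),\qquad M(\eta)=\sum_{k\ne0}\nabla^2\Gamma(k)e^{ik\cdot\eta},
$$

where the series converges in $L^2$. The remainder and each $(1-e^{i\eta_j})M(\eta)$ have summable Fourier coefficients. So the symbol is norm continuous on the punctured torus $\eta\ne0$.

The matrix $M$ is real, symmetric, trace free and not identically zero. By cubic symmetry, it vanishes at $(\pi,\dots,\pi)$. For a ball, $B_0$ acts on constants as $1/d$, which is an isolated point of its spectrum. The top of the symbol's spectrum near $1/d$ is therefore a continuous function of $\eta\neq0$, equal to

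$$
\frac1d+|\omega|\max\sigma(M(\eta))+O(\rho|\omega|).
$$

For small $\rho$ this function is not constant, so $\sigma_{\rm bulk}$ contains an interval. Thus Theorem 2 applies on intervals where no contrast admits a uniform energy estimate.
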